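\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\cL{\mathcal{L}}
\newcommand\ad{\operatorname{ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\GL{\operatorname{GL}}

\begin{document}

\title[Nilpotent Lie algebras are not rigid]{Complex nilpotent Lie algebras are not rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Vergne's conjecture: no complex nilpotent Lie algebra of dimension $n\ge 2$ is rigid in the variety of $n$-dimensional Lie algebras. We also show that every irreducible component of this variety which contains no perfect algebra has dimension at least $n^2-n$.
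\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

All Lie algebras in this paper are finite dimensional and complex. The Lie brackets on $\CC^n$ form an affine algebraic set $\cL_n\subset\Hom(\Lambda^2\CC^n,\CC^n)$, and the orbits of $\GL_n$ on $\cL_n$ are the isomorphism classes. A Lie algebra $L$ is \emph{rigid} if its orbit $O(L)$ is open in $\cL_n$. The conjecture known as \emph{Vergne's conjecture}, after \cite{V}, asserts that a nilpotent Lie algebra of dimension $n\ge2$ is never rigid. For such an algebra one has $H^2(L,L)\ne0$ by \cite{Dix}, but this does not decide the question, as there are rigid algebras with $H^2(L,L)\neq 0$ \cite{R}. The closest earlier result known to us is due to Carles \cite{C}, who showed that a counterexample, and each of its codimension one ideals, would have to be \emph{characteristically nilpotent}, that is, to have only nilpotent derivations. Among characteristically nilpotent algebras, explicit deformations have been found in special cases, for instance in dimension $7$ \cite{HT} and for filiform algebras of dimension at most $11$ \cite{TV}. Here we prove the conjecture in general.

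Given a Lie algebra $I$ and a derivation $\theta$ of $I$, let $I(\theta)$ be the Lie algebra $I\oplus\CC u$ in which $I$ is an ideal and $[u,x]=\theta x$ for $x\in I$. Every Lie algebra which is not \emph{perfect} (that is, $[L,L]\ne L$) has this form. This form also appears in the method by which Cairns, Jessup and Nikolayevsky \cite{CJN} study the action of the centre on cohomology: present the algebra by one-dimensional extensions, and turn the problem into one about the nilpotent operator $\theta$. In our setting the natural candidates for deformations are the algebras $I(\theta+tD)$ with $D\in\Der I$, which were used by Grunewald and O'Halloran \cite{GO}. The difficulty is to certify that a candidate is nontrivial, since an isomorphism between two such algebras need not preserve $I$. In \cite{CJN} the ideal is fixed and abelian, and nontriviality comes from the Lefschetz property of a $2$-form. We instead let $I$ range over the projective space of all codimension one ideals, and use the fact that the hyperplane class is not torsion on any closed subvariety of positive dimension. This singles out an ideal for which the deformation works.

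Our main result is as follows.

\begin{theorem}
No nilpotent Lie algebra of dimension $n\ge2$ is rigid.

More generally, let $L$ be a Lie algebra with non-zero centre and with $\dim L/[L,L]\ge2$. Then there exist a presentation $L=I(\theta)$ and a derivation $D$ of $I$ such that $I(\theta+tD)\cong L$ for only finitely many $t\in\CC$.
\end{theorem}

The proof also gives the following.

\begin{corollary}
{\ }
\begin{enumerate}[{\rm (1)}]
  \item \label{it:comp}
  Every irreducible component of $\cL_n$ which contains no perfect algebra has dimension at least $n^2-n$. So does every irreducible component of the variety of solvable Lie algebras of dimension $n$.

  \item \label{it:rigid}
  If $L$ is rigid and not perfect, then $\dim\Der L=\dim L$. If in addition $\dim L/[L,L]\ge2$, then $L$ has zero centre and all its derivations are inner.
\end{enumerate}
\end{corollary}

Assertion~\eqref{it:rigid} was proved in \cite{C} for algebras whose radical is not nilpotent. Neither hypothesis in the second part of the Theorem can be dropped: both $\mathfrak{gl}_2$ and the direct sum of two copies of the non-abelian $2$-dimensional algebra are rigid. Their orbits also attain the bound in~\eqref{it:comp}. When $L$ is nilpotent the algebras $I(\theta+tD)$ are solvable, so $L$ is not rigid even among solvable algebras. The proofs work over any algebraically closed field of characteristic zero; we make no claim about rigidity over $\mathbb{R}$.

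\section{Preliminaries}
\label{s:pre}

Throughout, $n\ge2$ and $m=n-1$, and topological terms refer to the Zariski topology. The group $\GL_n$ acts on $\cL_n$ by $(g\cdot\mu)(x,y)=g\mu(g^{-1}x,g^{-1}y)$, so that $g$ is an isomorphism from $\mu$ to $g\cdot\mu$. We use the following standard facts about algebraic group actions in characteristic zero \cite{B}. The orbit $O(L)$ is locally closed and is isomorphic, as a variety, to $\GL_n/\Aut L$. The set $\overline{O(L)}\setminus O(L)$ is a union of orbits of smaller dimension. The Lie algebra of $\Aut L$ is $\Der L$, and hence
\begin{equation}\label{eq:orbit}
\dim O(L)=n^2-\dim\Der L.
\end{equation}

\subsection{Reduction to a finiteness statement}
\label{ss:reduction}

Both results will be deduced from the next statement.

\begin{proposition}\label{p:finite}
Let $L$ be a Lie algebra of dimension $n$ which is not perfect. Then there exist a codimension one ideal $I$ of $L$ and a derivation $E$ of $I$ such that only finitely many codimension one ideals of $I(E)$ are isomorphic to $I$.
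\end{proposition}

The deduction compares two dimensions. The first lemma bounds the dimension of the orbit. We claim no novelty for it; the argument for part~\eqref{it:nil} is that of Dixmier \cite{Dix}, written in the notation of \cite{CJN}. Only part~\eqref{it:nil} is needed for Vergne's conjecture.

\begin{lemma}\label{l:der}
Let $L$ be a Lie algebra of dimension $n$ with centre $Z$, and let $b=\dim L/[L,L]$.
\begin{enumerate}[{\rm (a)}]
  \item \label{it:nil}
  If $L$ is nilpotent, then $\dim\Der L\ge n+1$.

  \item \label{it:centre}
  If $Z\ne0$ and $b\ge1$, then $\dim\Der L\ge n+b-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we use the equality
\begin{equation}\label{eq:der}
\dim\Der L=n-\dim Z+\dim H^1(L,L).
\end{equation}

\eqref{it:nil} Consider any Lie algebra $K=I(\theta)$ and any finite dimensional $K$-module $M$. Let $u^*\in K^*$ be given by $u^*(u)=1$ and $u^*(I)=0$, and let $\theta$ also denote the action of $u$ on the $M$-valued cochains of $I$. Every $M$-valued cochain of $K$ is uniquely of the form $u^*\wedge\alpha+\beta$, where $\alpha$ and $\beta$ are cochains of $I$, and
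\begin{equation*}
d_K(u^*\wedge\alpha+\beta)=u^*\wedge(\theta\beta-d_I\alpha)+d_I\beta.
\end{equation*}
This gives an exact sequence
\begin{equation*}
H^0(I,M)\xrightarrow{\theta}H^0(I,M)\to H^1(K,M)\to H^1(I,M)\xrightarrow{\theta}H^1(I,M).
\end{equation*}
The cokernel of the first map has the same dimension as its kernel, which is $H^0(K,M)$. Therefore
\begin{equation}\label{eq:h1}
\dim H^1(K,M)=\dim H^0(K,M)+\dim\ker\big(\theta|_{H^1(I,M)}\big).
\end{equation}

Now let $L$ be nilpotent and write $L=I(\theta)$. Taking $K=M=L$ in \eqref{eq:h1} and using \eqref{eq:der} we get
\begin{equation*}
\dim\Der L=n+\dim\ker\big(\theta|_{H^1(I,L)}\big).
\end{equation*}
The algebra $I$ is non-zero and nilpotent, so it has a codimension one ideal of its own. Hence \eqref{eq:h1} applies with $K=I$ and $M=L$, and shows that
\begin{equation*}
\dim H^1(I,L)\ge\dim H^0(I,L)\ge\dim Z>0.
\end{equation*}
As $\ad u$ is nilpotent, $\theta$ acts nilpotently on the non-zero space $H^1(I,L)$, and so it has a non-zero kernel there.

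\eqref{it:centre} Let $A=L/[L,L]$, and let $C$ be the centraliser of $[L,L]$ in $L$. Then $C$ is an $A$-module with $H^0(A,C)=Z$. The natural map $H^1(A,C)\to H^1(L,L)$ is injective, because an inner derivation $\ad y$ vanishes on $[L,L]$ only when $y\in C$. Put $h_i=\dim H^i(A,C)$. By \eqref{eq:der} it suffices to prove that $h_1\ge h_0+b-1$.

Let $S$ be the symmetric algebra of $A$. The cochain complex of $A$ with values in $C$ is dual to the Koszul complex of the $S$-module $C^*$, so $h_i=\dim\Tor_i^S(\CC,C^*)$. Let $R$ and $Q$ be the localisations of $S$ and $C^*$ at the maximal ideal generated by $A$. Then $Q$ has a minimal presentation $R^{h_1}\to R^{h_0}\to Q\to0$. The module $Q$ has finite length, and it is non-zero because $h_0=\dim Z>0$. Since $\dim R=b\ge1$, it follows that $h_1\ge h_0$ and that the $h_0\times h_0$ minors of the presentation matrix generate a proper ideal of height $b$. But in a Noetherian ring, a proper ideal generated by the $r\times r$ minors of an $r\times s$ matrix, $r\le s$, has height at most $s-r+1$ \cite{EN}. Thus $b\le h_1-h_0+1$.
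\end{proof}

The second lemma measures the family of all extensions of a given algebra. Let $I$ be a Lie algebra of dimension $m$. We realise $I$ on the hyperplane $H_0=\CC^m\subset\CC^n$ and take $u$ to be the last basis vector, so that $E\mapsto I(E)$ is an affine map from $\Der I$ to $\cL_n$. Define
\begin{equation*}
X_I=\overline{\GL_n\cdot\{I(E)\,|\,E\in\Der I\}}\subset\cL_n.
\end{equation*}
This set is closed and $\GL_n$-invariant. It is irreducible, being the closure of the image of $\GL_n\times\Der I$.

\begin{lemma}\label{l:dim}
Suppose that, for some $E\in\Der I$, only finitely many codimension one ideals of $I(E)$ are isomorphic to $I$. Then $\dim X_I=n^2-n$.
\end{lemma}

\begin{proof}
Let $\PP^m$ be the space of hyperplanes of $\CC^n$, and let $P\subset\cL_n\times\PP^m$ be the set of pairs $(\mu,H)$ such that $H$ is an ideal of $\mu$ isomorphic to $I$. A bracket for which $H_0$ is an ideal is the same thing as a bracket $\nu$ on $H_0$ together with a derivation of $\nu$. So the fibre of $P$ over $H_0$ is
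\begin{equation*}
F=\{(\nu,B)\in O(I)\times\End H_0\,|\,B\in\Der\nu\}.
\end{equation*}
The set $F$ is closed in $O(I)\times\End H_0$, and is irreducible as it is the image of $\GL_m\times\Der I$. It projects onto $O(I)$ with all fibres of dimension $\dim\Der I$, and so $\dim F=m^2$ by \eqref{eq:orbit}.

The set $P$ is $\GL_n$-invariant, and the map $\GL_n\to\PP^m$, $g\mapsto gH_0$, has local sections. Hence $P$ is locally closed and is a locally trivial bundle over $\PP^m$ with fibre $F$. It is therefore an irreducible variety of dimension $m+m^2=n^2-n$.

The projection $(\mu,H)\mapsto\mu$ is a dominant morphism $P\to X_I$. Its fibre over $I(E)$ is non-empty, and is finite by assumption. Since every non-empty fibre has dimension at least $\dim P-\dim X_I$, we obtain $\dim X_I=\dim P$.
\end{proof}

\begin{proof}[Deduction of the Theorem and the Corollary from Proposition~\ref{p:finite}]
Let $L$ be a Lie algebra of dimension $n$ which is not perfect. Take the ideal $I$ given by Proposition~\ref{p:finite} and write $L=I(\theta)$. By Lemma~\ref{l:dim},
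\begin{equation}\label{eq:main}
O(L)\subset X_I\qquad\text{and}\qquad\dim X_I=n^2-n.
\end{equation}

Suppose that $L$ is nilpotent, or that $L$ has non-zero centre and $\dim L/[L,L]\ge2$. Then $\dim O(L)<n^2-n$ by Lemma~\ref{l:der} and \eqref{eq:orbit}. So the closed invariant set $\overline{O(L)}$ does not contain $X_I$, and there exists $\theta'\in\Der I$ with $I(\theta')\notin\overline{O(L)}$. Put $D=\theta'-\theta$. The set of $t\in\CC$ for which $I(\theta+tD)\in\overline{O(L)}$ is closed and does not contain $1$, hence is finite. In particular, $O(L)$ meets a line contained in $\cL_n$ in a finite non-empty set, and so $O(L)$ is not open. This proves the Theorem.

For assertion~\eqref{it:comp} of the Corollary, choose $L$ in the given component and in no other. The irreducible set $X_I$ contains $L$, so it lies in that component, and \eqref{eq:main} gives the bound. If $L$ is solvable, then so are all the algebras in $X_I$, and the same argument applies to the variety of solvable algebras.

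For assertion~\eqref{it:rigid}, if $O(L)$ is open in $\cL_n$, then it is open and non-empty in $X_I$. Thus $\dim\Der L=n$ by \eqref{eq:orbit} and \eqref{eq:main}. If moreover $\dim L/[L,L]\ge2$, then the centre is zero by Lemma~\ref{l:der}\eqref{it:centre}, and so $\ad L$ is an $n$-dimensional subspace of $\Der L$ and equals it.
\end{proof}

The same argument shows that whenever $L$ has non-zero centre, $O(L)$ has codimension at least $\dim L/[L,L]-1$ in $X_I$.

\subsection{Traces and determinants}
\label{ss:trace}

Two observations are needed for the proof of Proposition~\ref{p:finite}. Recall that a Lie algebra $K$ is \emph{unimodular} if the linear form $\tau_K(x)=\tr\ad x$ is zero.

\begin{lemma}\label{l:unimod}
If $K$ is unimodular, then so is every codimension one ideal of $K$. If $K$ is not unimodular, then exactly one codimension one ideal of $K$ is unimodular.
\end{lemma}

\begin{proof}
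Let $J$ be a codimension one ideal. For $x\in J$ the operator $\ad x$ maps $K$ into $J$, so $\tau_J(x)=\tau_K(x)$. Thus $J$ is unimodular if and only if $J\subset\ker\tau_K$. As $\tau_K$ vanishes on $[K,K]$, its kernel is an ideal, and both assertions follow.
\end{proof}

The second observation is that an algebra with only traceless derivations has a volume form which is canonical up to a root of unity.

\begin{lemma}\label{l:det}
Let $I$ be a Lie algebra of dimension $m$ all of whose derivations have trace zero. Then there exist an even integer $N>0$ and a nowhere zero regular function $\Delta$ on $O(I)\subset\cL_m$ such that
\begin{equation*}
\Delta(g\cdot\nu)=(\det g)^N\Delta(\nu)\qquad\text{for all }g\in\GL_m,\ \nu\in O(I).
\end{equation*}
\end{lemma}

\begin{proof}
The differential of the character $\det:\Aut I\to\CC^*$ is the trace on $\Der I$, which is zero. So this character is trivial on the identity component of $\Aut I$. An algebraic group has finitely many components, and hence $\det^N=1$ on $\Aut I$ for some even $N>0$. The function $\det^N$ on $\GL_m$ then descends to a regular function $\Delta$ on $\GL_m/\Aut I\cong O(I)$, which has the stated properties.
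\end{proof}

\section{Proof of Proposition~\ref{p:finite}}
\label{s:proof}

We distinguish three cases. The first two are immediate from Lemma~\ref{l:unimod}.

\smallskip

\underline{Case 1.} Suppose $L$ is not unimodular. Let $I$ be its unique unimodular codimension one ideal, and choose $E$ with $L=I(E)$. No other codimension one ideal of $I(E)$ is isomorphic to $I$.

\smallskip

\underline{Case 2.} Suppose $L$ is unimodular, and some codimension one ideal $I$ of $L$ has a derivation $E$ with $\tr E\ne0$. Then $I$ is unimodular, while $I(E)$ is not, as $\tr\ad u=\tr E$. Again no other codimension one ideal of $I(E)$ is isomorphic to $I$.

\smallskip

\underline{Case 3.} Suppose that every derivation of every codimension one ideal of $L$ has trace zero. (This covers all the nilpotent algebras left open in \cite{C}.)

Let $W\subset L^*$ be the annihilator of $[L,L]$; it is non-zero by assumption. The codimension one ideals of $L$ are the subspaces $I_\phi=\ker\phi$, where $[\phi]\in\PP(W)$. Choose among them an ideal $I$ whose orbit $O(I)\subset\cL_m$ has the \emph{smallest dimension}, and define
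\begin{equation*}
Y=\{[\phi]\in\PP(W)\,|\,I_\phi\cong I\}.
\end{equation*}
We will show that $Y$ is finite. The Proposition then follows by choosing $E$ with $L=I(E)$.

We first check that $Y$ is closed. Fix a basis $x_1,\dots,x_n$ for $L$. The open sets $U_i=\{[\phi]\in\PP(W)\,|\,\phi(x_i)\ne0\}$ cover $\PP(W)$, and each of them is either empty or an affine space. For $[\phi]\in U_i$ the vectors
\begin{equation}\label{eq:basis}
x_k-\frac{\phi(x_k)}{\phi(x_i)}\,x_i,\qquad k\ne i,
\end{equation}
form a basis for $I_\phi$. The coordinates of an element of $I_\phi$ in this basis are its coefficients at $x_k$, $k\ne i$. So the structure constants of $I_\phi$ in this basis are regular functions of $[\phi]$, and they define a morphism $\sigma_i:U_i\to\cL_m$. The set $\overline{O(I)}\setminus O(I)$ consists of orbits of dimension less than $\dim O(I)$, and so by the choice of $I$ it does not meet the image of $\sigma_i$. Hence
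\begin{equation*}
Y\cap U_i=\sigma_i^{-1}(O(I))=\sigma_i^{-1}\big(\overline{O(I)}\big)
\end{equation*}
is closed in $U_i$ for every $i$. Thus $Y$ is closed in $\PP(W)$. We regard it as a reduced projective variety, possibly reducible.

Now take $N$ and $\Delta$ as in Lemma~\ref{l:det}. The restriction of $\sigma_i$ to $Y\cap U_i$ is a morphism to $O(I)$, so $\delta_i=\Delta\circ\sigma_i$ is a nowhere zero regular function on $Y\cap U_i$. We claim that
\begin{equation}\label{eq:transition}
\delta_j=\Big(\frac{\phi(x_j)}{\phi(x_i)}\Big)^{N}\delta_i\qquad\text{on }Y\cap U_i\cap U_j.
\end{equation}
Fix $[\phi]\in Y\cap U_i\cap U_j$. Let $e_i:\CC^m\to I_\phi$ be the linear isomorphism given by the basis \eqref{eq:basis}, and let $\omega_i\in\Lambda^mI_\phi$ be the exterior product of the vectors of that basis. Then $\omega_i\wedge x_i=\pm x_1\wedge\dots\wedge x_n$, and $\omega_i\wedge y=0$ for $y\in I_\phi$. It follows that
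\begin{equation*}
\phi(x_i)\,\omega_i\wedge w=\pm\phi(w)\,x_1\wedge\dots\wedge x_n\qquad\text{for all }w\in L.
\end{equation*}
The same holds with $j$ in place of $i$. As $\Lambda^mI_\phi$ is one-dimensional, we get $\phi(x_i)\,\omega_i=\pm\phi(x_j)\,\omega_j$. The element $g=e_j^{-1}e_i\in\GL_m$ satisfies $g\cdot\sigma_i([\phi])=\sigma_j([\phi])$ and $\omega_i=(\det g)\,\omega_j$. Therefore $\det g=\pm\phi(x_j)/\phi(x_i)$, and \eqref{eq:transition} follows from Lemma~\ref{l:det} because $N$ is even.

Finally, let $Y_0$ be an irreducible component of $Y$, and choose $i$ such that $Y_0$ meets $U_i$. By \eqref{eq:transition}, the regular functions
\begin{equation*}
\Big(\frac{\phi(x_i)}{\phi(x_j)}\Big)^{N}\delta_j\qquad\text{on }Y\cap U_j,\quad j=1,\dots,n,
\end{equation*}
agree on the overlaps. They define a regular function $f$ on $Y$ which is non-zero precisely on $Y\cap U_i$. A regular function on an irreducible projective variety is constant, so $f$ is a non-zero constant on $Y_0$, and hence $Y_0\subset U_i$. But then the affine coordinates of $U_i$ are also regular, and therefore constant, on $Y_0$. So $Y_0$ is a point. Thus $Y$ is finite, which completes the proof. \qed

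\end{document}
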